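\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Lob}{Lob}

\begin{document}

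\title[Chern--Simons invariants of branched covers]{Chern--Simons Invariants of Cyclic Branched Covers are Almost Always Irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J28, 11J72; Secondary 57K31, 11J91}
\keywords{Chern--Simons invariant, rho invariant, homology 3--sphere, branched cover, Lobachevsky function}

\begin{abstract}
An arc of $SU(2)$ representations of a knot group determines flat connections on the $n$--fold cyclic branched covers of the knot. Suppose the peripheral image of the arc is not straight. It is shown that, for almost all $n$, almost all of these connections have irrational Chern--Simons and rho invariants. More strongly, almost every $r$--tuple of invariants satisfies no polynomial relation of degree at most $n^c$, even if the relation may involve $\pi$ and the $n$--th roots of unity. This applies to every hyperbolic two-bridge knot, and to the homology spheres branched over a Whitehead double of the trefoil. The same conclusion holds for the values of the Lobachevsky function at rational angles and for the volumes of regular spherical tetrahedra with rational dihedral angle.
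\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the arithmetic nature of the Chern--Simons and rho invariants of flat $SU(2)$ connections. Our aim is to show that, in natural families of 3--manifolds, rational values are rare, and so are algebraic relations between different values.

There are several reasons for wanting to know this. Boden, Herald, Kirk and Klassen \cite{BHKK} computed these invariants for surgeries on $(2,q)$ torus knots, on the way to the $SU(3)$ Casson invariant of \cite{BH}. They found fractions with explicit denominators, and they ended by raising the question whether the Chern--Simons invariants are rational for all homology spheres. The question is a close relative of the problem of Cheeger and Simons on spherical simplices with rational dihedral angles \cite{CS}. It arose again in instanton Floer theory, where certain Chern--Simons values are homology cobordism invariants \cite{NST}, and Mares, Nozaki and Taniguchi \cite{MNT} record it as open for closed 3--manifolds. Moreover, one expects far more than an occasional irrational value. Ramakrishnan's conjecture (see \cite{NY}) predicts that all rational linear relations among Chern--Simons invariants come from the Bloch group, and Milnor \cite{Mil} conjectured a precise independence statement for the volumes of ideal tetrahedra with rational angles. The problem, then, is to describe the typical value.

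To explain the results we recall how the connections arise. Let $K$ be a knot with meridian $\mu$ and longitude $\lambda$, and let $\rho_x$, $x\in I$, be an arc of $SU(2)$ representations of its group with $\rho_x(\mu)=e^{2\pi ix}$ and $\rho_x(\lambda)=e^{2\pi iy(x)}$. Each fraction $a/n\in I$ gives a flat connection $A_{n,a}$ on the $n$--fold cyclic branched cover $X_n$, so that $X_n$ carries about $|I|n$ of them. For torus knots the function $y$ is affine. We call the arc \emph{curved} if it is not.

The main result is Theorem \ref{main}. Given a curved arc, an integer $r\ge1$ and $\ep>0$, it provides a constant $c>0$ such that the following holds for all but $O(N^\ep)$ of the integers $n\le N$. For all but $rn^{r-c}$ choices of $(a_1,\dots,a_r)$, the numbers
$$\pi,\quad cs(A_{n,a_1}),\quad\dots,\quad cs(A_{n,a_r})$$
satisfy no nonzero polynomial equation of degree at most $n^c$ over $\QQ(e^{2\pi i/n})$. In particular almost all of the invariants are irrational, and are not even algebraic of degree at most $n^c$. The same is true of the rho invariants. Every hyperbolic two-bridge knot has a curved arc (Proposition \ref{twobridge}). So does a Whitehead double of the trefoil, whose branched covers are all homology spheres, and this answers the question of \cite{BHKK} in the negative (Theorem \ref{spheres}). The underlying arithmetic statement is Theorem \ref{arith}. It also shows that, for almost all denominators, Milnor's conjecture holds for almost all subsets of any fixed size, and that almost all regular spherical tetrahedra with rational dihedral angle have volume outside $\QQ\pi^2$ (Corollary \ref{volumes}).

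The closest arithmetic results in the literature concern particular numbers or the dimension of a span. Calegari, Dimitrov and Tang \cite{CDT} proved that $1$, $\zeta(2)$ and $L(2,\chi_{-3})$ are linearly independent. Lai and Li \cite{LL} gave a logarithmic lower bound for the dimension of the span of certain combinations of Hurwitz zeta values with denominator $n$; see also \cite{CM}. Our numbers are essentially values of $G$--functions at roots of unity, and the classical theory \cite{And} does not reach them, since it needs points of small degree very near the origin. There is a second obstacle. The derivative of the Chern--Simons invariant along the arc is a logarithm, and its values remain transcendental whatever is assumed about the invariant. We remove the logarithm by subtracting a correction term which depends on the point. We overcome the large degree by treating many $n$ at once and by dilating the variable by several primes.

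The tools are borrowed from several places. The formula for the invariants is that of Kirk and Klassen \cite{KK}, in the form given in \cite{BHKK}. The estimate in Section \ref{seccount} uses an interpolation determinant, as in Laurent \cite{Lau} and Bombieri--Pila \cite{BP}. Its zero estimate is a Wronskian argument of the kind due to Shidlovsky and Bertrand--Beukers \cite{BB}, and the passage to a submodule of least slope is the Harder--Narasimhan device familiar from \cite{FW}. The averaging in Section \ref{secvalues} is that of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. The method counts exceptions. It does not decide the nature of any one invariant, and it does not prove transcendence.

\section{Preliminaries}

\subsection{Independence and admissible functions}
Write $\zeta_n=e^{2\pi i/n}$, and let $\varphi$ be Euler's function. A set of positive integers is \emph{$\ep$--sparse} if it has $O(N^\ep)$ elements below $N$.

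\begin{definition}\label{defind}
Complex numbers $\theta_1,\dots,\theta_r$ are \emph{$(n,d)$--independent} if no nonzero polynomial over $\QQ(\zeta_n)$ of total degree at most $d$ vanishes at $(\pi,\theta_1,\dots,\theta_r)$.
\end{definition}

This property is unaffected if the numbers are multiplied by nonzero rationals or translated by rationals. We will establish it for values of the following functions.

\begin{definition}
Let $I\subset(0,1)$ be a compact interval of positive length. A function $f$, holomorphic near $I$, is \emph{admissible} if $f'=\kappa y$ for a constant $\kappa\in\CC^*$ and a function $y$ such that
\begin{enumerate}
\item[(i)] the points $(e^{2\pi ix},e^{2\pi iy(x)})$ lie on an algebraic curve defined over $\QQ$, and
\item[(ii)] $y$ is not affine.
\end{enumerate}
\end{definition}

\subsection{Flat connections on branched covers}
We follow the conventions of \cite{BHKK}. Thus $SU(2)$ is the group of unit quaternions, and for a connection $A$ on a closed oriented 3--manifold $X$,
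$$cs(A)=\int_X\CS(A),\qquad \CS(A)=\tfrac1{8\pi^2}\tr\bigl(A\wedge dA+\tfrac23A\wedge A\wedge A\bigr).$$
Gauge transformations change $cs(A)$ by integers. For flat $A$, let $\varrho_X(A)$ be the rho invariant of the odd signature operator with coefficients in $\CC^2$. The index theorem of \cite{APS} gives
\begin{equation}\label{rhocs}
\varrho_X(A)+4\,cs(A)\in\ZZ;
\end{equation}
see the proof of Theorem 5.7 in \cite{BHKK}.

Let $K$ be a knot in a homology sphere, with exterior $Z$, meridian $\mu$ and null-homologous longitude $\lambda$.

\begin{definition}
An \emph{arc} for $K$ is a real analytic family $\rho_x\colon\pi_1Z\to SU(2)$, parameterized by a compact interval $I\subset(0,\frac12)$ of positive length, with
$$\rho_x(\mu)=e^{2\pi ix},\qquad\rho_x(\lambda)=e^{2\pi iy(x)}$$
for a real analytic function $y$. It is \emph{curved} if $y$ is not affine.
\end{definition}

Let $Z_n$ be the $n$--fold cyclic cover of $Z$. The branched cover $X_n$ is obtained from $Z_n$ by attaching a solid torus $Y$ with meridian $\mu^n$. If $a/n\in I$, then $\rho_{a/n}(\mu^n)=1$, so the restriction of $\rho_{a/n}$ to $\pi_1Z_n$ descends to $\pi_1X_n$. Let $A_{n,a}$ be a flat connection with this holonomy. We do not require $a$ to be prime to $n$.

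\subsection{The Chern--Simons invariants}
The next formula is standard (compare \cite{KK,HLM}).

\begin{proposition}\label{csformula}
For any arc there is a function $f$ on $I$ with $f'=2y$ such that
$$cs(A_{n,a})\equiv n\,f(a/n)\pmod\ZZ$$
whenever $a/n\in I$. If the arc is curved, then $f$ is admissible.
\end{proposition}

\begin{proof}
Let $s,t$ be angular coordinates on $\partial Z$ along $\mu,\lambda$. Choose a smooth path $C_x$ of flat connections on $Z$ with holonomy $\rho_x$, equal to $-xi\,ds-y(x)i\,dt$ near the boundary. Lemma 5.6 of \cite{BHKK} gives
$$\frac{d}{dx}\int_Z\CS(C_x)=y-xy'.$$
Hence $f(x)=\int_Z\CS(C_x)+xy(x)$ satisfies $f'=2y$.

Put $x=a/n$. Pulling $C_x$ back to $Z_n$ multiplies its integral by $n$, and the boundary value becomes $-ai\,ds-y(x)i\,dt$ in the coordinates of $\partial Z_n$. The proof of Theorem 5.5 in \cite{BHKK} extends this boundary value to a flat connection on $Y$ with integral $a\,y(x)$. The two integrals add up to $nf(x)$.

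Finally, the pairs of eigenvalues of $\mu$ and $\lambda$ under the $SL(2,\CC)$ representations of $\pi_1Z$ lie on a curve defined over $\QQ$ \cite{CCGLS}.
\end{proof}

\begin{example}\label{trefoil}
The right hand trefoil has irreducible representations with $\frac1{12}<x<\frac5{12}$ and $y=\frac12-6x$ \cite[Section 5.4]{BHKK}. Here $f(x)=-6(x-\frac1{12})^2$. For $n=5$ one obtains $-\frac{49}{120}$ and $-\frac1{120}$ modulo $\ZZ$, the familiar invariants of $\Sigma(2,3,5)$.

Whenever $y$ is affine, $f$ is a polynomial of degree at most two, so any four of its values at rational points are linearly dependent over $\QQ$. Thus the main theorem fails for every arc that is not curved.
\end{example}

\section{Counting special values of differential systems}\label{seccount}

This section bounds the number of roots of unity at which solutions of a linear differential system can take values in a small rational vector space. Knots play no part in it.

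\subsection{Systems and their submodules}
The norm $\|\cdot\|$ of a polynomial is the sum of the absolute values of its coefficients. The norm of a matrix of polynomials is the largest row sum of the norms of its entries.

Fix a nonzero $q\in\ZZ[z]$ and an $M\times M$ matrix $\Omega$ over $\ZZ[z]$, and consider the system
\begin{equation}\label{system}
qF'=\Omega F
\end{equation}
for a column vector $F$. Every solution satisfies $q^tF^{(t)}/t!=\Omega_tF$, where $\Omega_0$ is the identity and
\begin{equation}\label{recursion}
(t+1)\Omega_{t+1}=q\Omega_t'-tq'\Omega_t+\Omega_t\Omega.
\end{equation}
The following is a form of Galochkin's condition from the theory of $G$--functions \cite{And}.

\begin{definition}
The system has \emph{size at most $\sigma$} if $\|q\|\le e^\sigma$, if $\|\Omega_t\|\le e^{\sigma t}$ for all $t$, and if for each $T$ there is a positive integer $\fd_T\le e^{\sigma T}$ such that $\fd_T\Omega_t$ has entries in $\ZZ[z]$ for all $t\le T$.
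\end{definition}

For a row vector $P\in\QQ(z)^M$ set $\nabla P=qP'+P\Omega$, so that $q(PF)'=(\nabla P)F$ for every solution $F$. A \emph{submodule} is a $\QQ(z)$--subspace $\cE\subset\QQ(z)^M$ preserved by $\nabla$.

The intersection $\cE\cap\QQ[z]^M$ is a direct summand of $\QQ[z]^M$. A \emph{basis matrix} for $\cE$ is a matrix $E$ over $\ZZ[z]$ whose rows are a $\QQ[z]$--basis of this intersection. Since $\nabla$ preserves the intersection, $EF$ satisfies a system of the form (\ref{system}) with the same $q$ and a matrix over $\QQ[z]$. In particular, $EF$ is determined by its value at any point where $q\ne0$. This applies to formal power series solutions as well.

\subsection{The counting theorem}
Here is the main result of the section. Its proof occupies the next two subsections.

\begin{theorem}\label{count}
Suppose (\ref{system}) has size at most $\sigma$. Let $U$ be the closed disc of radius $\eta\le\frac12$ about a point $z_0$ of the unit circle. Let $\Xi$ be a set of $k\ge1$ roots of unity $\xi$ with $|\xi-z_0|\le\eta/4$ and $q(\xi)\neq0$. For each $\xi\in\Xi$ let $F_\xi$ be a solution holomorphic near $U$. Suppose that $\ell$ and $B$ are positive integers such that
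\begin{enumerate}
\item[\rm(i)] the solutions $F_\xi$ span a complex vector space of dimension at most $\ell$;
\item[\rm(ii)] for each $\xi$, the $\QQ(\xi)$--span of the entries of $F_\xi(\xi)$ has dimension at most $B$ over $\QQ$;
\item[\rm(iii)] there is a submodule $\cE_0$ of dimension at least $16\ell B$ such that each nonzero $P\in\cE_0$ has $PF_\xi\not\equiv0$ for at least half of the $\xi\in\Xi$.
\end{enumerate}
Then
$$k\le50\,\ell B\,\bigl(4\sigma+\log(24k/\eta)\bigr).$$
\end{theorem}

Notice that the bound does not involve the heights of the linear relations implicit in (ii). This is essential, because nothing is known in advance about the denominator of a rational Chern--Simons invariant.

\subsection{A zero estimate}
If $\xi\in\Xi$ has order $n$, let $\iota_\xi\colon\QQ(\zeta_n)\to\CC$ be the embedding taking $\zeta_n$ to $\xi$. By (ii), the vector $F_\xi(\xi)$ is a complex linear combination of at most $B/\varphi(n)$ vectors $\iota_\xi(h)$ with $h\in\QQ(\zeta_n)^M$. Let $H_n$ be the $\QQ(\zeta_n)$--span of the vectors $h$ so chosen for all $\xi$ of order $n$. Then
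\begin{equation}\label{total}
\sum_n\varphi(n)\dim H_n\le kB.
\end{equation}
Here and below, $n$ runs over the orders of the elements of $\Xi$.

For a nonzero submodule $\cE$ with basis matrix $E$, put $h_n(\cE)=\dim E(\zeta_n)H_n$ and define the \emph{slope}
$$\omega(\cE)=\frac{1}{\dim\cE}\sum_n\varphi(n)h_n(\cE).$$
Only finitely many slopes occur. From now on $\cE$ is a nonzero submodule of $\cE_0$ of least slope, $E$ is a basis matrix for it, $s=\dim\cE$ and $\omega=\omega(\cE)$. By (\ref{total}) and (iii),
\begin{equation}\label{slopes}
s\omega\le kB,\qquad\omega\le\omega(\cE_0)\le\frac{k}{16\ell}.
\end{equation}

Choose vectors $h_{n,i}\in H_n$, $1\le i\le h_n(\cE)$, with entries in $\ZZ[\zeta_n]$, whose images under $E(\zeta_n)$ are a basis of $E(\zeta_n)H_n$. The formal solution with initial value $h_{n,i}$ is
\begin{equation}\label{formal}
F_{n,i}=\sum_{t\ge0}q(\zeta_n)^{-t}\,\Omega_t(\zeta_n)h_{n,i}\,(z-\zeta_n)^t.
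\end{equation}
Applying $\iota_\xi$ to it gives a formal solution at $\xi$. Comparing initial values, we find complex constants $c_{\xi,i}$ with
\begin{equation}\label{true}
EF_\xi=\sum_ic_{\xi,i}\,\iota_\xi(EF_{n,i})
\end{equation}
as power series in $z-\xi$. Let $\Xi'$ be the set of $\xi$ for which some $c_{\xi,i}$ is nonzero, and let $k'=|\Xi'|$. By (iii), $k'\ge k/2$. In particular $\omega>0$.

Let $W_D$ be the rational vector space with basis $z^\nu E_b$, where $0\le\nu<D$ and $E_1,\dots,E_s$ are the rows of $E$. It has dimension $sD$.

\begin{lemma}\label{zero}
There is an integer $C_1$ with the following property. If $\omega T\ge D+C_1$, and $P\in W_D$ is such that every series $PF_{n,i}$ is divisible by $(z-\zeta_n)^T$, then $P=0$.
\end{lemma}

\begin{proof}
Suppose $P\ne0$ and $T\ge s$. Let $\cE'\subset\cE$ be the submodule generated by $P$, with dimension $s'$ and basis matrix $E'$. The vectors $P,\nabla P,\dots,\nabla^{s'-1}P$ are a basis of $\cE'$ and have polynomial entries. They are therefore the rows of $\Pi E'$, where $\Pi$ is a square matrix over $\QQ[z]$ with $\det\Pi\ne0$. Their entries have degree at most $D+C$, with $C$ depending only on $q$, $\Omega$ and $E$. Since $\det\Pi$ divides a nonzero maximal minor of $\Pi E'$,
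$$\deg\det\Pi\le s'(D+C).$$

Fix $n$. Each column vector $\Pi E'F_{n,i}$ is divisible by $(z-\zeta_n)^{T-s}$. The rows of $E'$ are polynomial combinations of those of $E$, so the vectors $E'(\zeta_n)h_{n,i}$ span $E'(\zeta_n)H_n$. Thus $h_n(\cE')$ of the columns $E'F_{n,i}$ have independent initial values. Complete them to a matrix $G$ that is invertible over the power series ring. The determinant of $\Pi G$, and hence that of $\Pi$, vanishes at $\zeta_n$ to order at least $h_n(\cE')(T-s)$.

As $\det\Pi$ has rational coefficients, the same holds at all $\varphi(n)$ conjugates of $\zeta_n$. Counting zeros gives $s'\omega(\cE')(T-s)\le s'(D+C)$. But $\omega(\cE')\ge\omega$, so $\omega T\le D+C+\omega s$. Any $C_1>C+\omega s$ will do.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Let $T\to\infty$ and put $D=\lfloor\omega T\rfloor-C_1$. Implied constants may depend on everything except $T$. We construct a determinant and compare two bounds for its logarithm at order $T^2$.

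\medskip\noindent\emph{Step 1: An integer matrix.}
For $0\le t<T$ and $P\in W_D$, let $\cL_{n,i,t}(P)$ be $\fd_Tq(\zeta_n)^t$ times the coefficient of $(z-\zeta_n)^t$ in $PF_{n,i}$. By (\ref{formal}), its values on the basis vectors $z^\nu E_b$ lie in $\ZZ[\zeta_n]$. Taking coordinates in the power basis of this ring, we obtain for each $t$ a total of $s\omega$ integer row vectors of length $sD$. Call them the rows of order $t$.

For large $T$ the basis vectors have degree at most $kT$. At any point of the unit circle, their Taylor coefficients of order less than $T$ are therefore bounded by a constant times $\binom{kT+T}{T}\le(6k)^T$. With (\ref{formal}) and the definition of size, this bounds all conjugates of the numbers $\cL_{n,i,t}(z^\nu E_b)$, and hence all entries of the rows, by
\begin{equation}\label{entries}
\exp\bigl((2\sigma+\log6k)T+O(\log T)\bigr).
\end{equation}

There are $s\omega T=sD+O(1)$ rows in all, and by Lemma \ref{zero} they have rank $sD$. After deleting $O(1)$ of them we have a square matrix whose determinant is a nonzero integer. For all but $O(1)$ values of $t$, no row of order $t$ has been deleted. Call these values \emph{intact}.

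\medskip\noindent\emph{Step 2: Changing rows.}
For $\xi\in\Xi'$, let $\cL_{\xi,t}(P)$ be $\fd_Tq(\xi)^t$ times the coefficient of $(z-\xi)^t$ in $PF_\xi$. By (\ref{true}),
$$\cL_{\xi,t}=\sum_ic_{\xi,i}\,\iota_\xi\cL_{n,i,t}.$$
Suppose $t$ is intact. First replace the rows of order $t$ by the rows $\iota\cL_{n,i,t}$, where $\iota$ runs over the embeddings of $\QQ(\zeta_n)$. Then, for each $\xi\in\Xi'$, replace one row $\iota_\xi\cL_{n,i,t}$ having $c_{\xi,i}\ne0$ by $\cL_{\xi,t}$. Different points $\xi$ involve disjoint sets of rows, so the combined operation is invertible. Its matrix does not depend on $t$ or $T$.

Doing this for every intact $t$, we arrive at a determinant $\Delta$ with
\begin{equation}\label{lower}
\log|\Delta|\ge-O(T).
\end{equation}
It has $R=k'T-O(1)$ rows of the form $\cL_{\xi,t}$, and its other entries are bounded by (\ref{entries}).

\medskip\noindent\emph{Step 3: The determinant is small.}
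By (i) there are $\ell$ solutions $G_1,\dots,G_\ell$, holomorphic near $U$, whose span contains every $F_\xi$. Expand
$$PG_\al=\sum_{j\ge0}r_{\al,j}(P)\Bigl(\frac{z-z_0}{\eta}\Bigr)^j.$$
Since $|z|\le2$ on $U$, Cauchy's estimate shows that each row vector $r_{\al,j}$ has entries $O(2^D)$, uniformly in $j$. The coefficient of $(z-\xi)^t$ in $((z-z_0)/\eta)^j$ has absolute value at most
$$\binom jt4^{t-j}\eta^{-t}\le2^{-j}(4/\eta)^T.$$
So $\cL_{\xi,t}$ is a linear combination of the $r_{\al,j}$ with coefficients $O\bigl(2^{-j}e^{2\sigma T}(4/\eta)^T\bigr)$.

Expand $\Delta$ multilinearly in these $R$ rows. A term vanishes unless its $R$ pairs $(\al,j)$ are distinct. Each $j$ then occurs at most $\ell$ times, so that $\sum j\ge R^2/2\ell-R$. The sum of $2^{-\sum j}$ over the surviving terms is at most
$$2^{-R^2/4\ell+R/2}\Bigl(\sum_{\al,j}2^{-j/2}\Bigr)^R=2^{-R^2/4\ell}e^{O(T)}.$$
Bound the determinant in each term by $(sD)!$ times the product of the largest entries of its rows. This gives
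$$\frac{\log|\Delta|}{T^2}\le-\frac{k'^2\log2}{4\ell}+k'\omega\log2+k'\bigl(2\sigma+\log\tfrac4\eta\bigr)+s\omega(2\sigma+\log6k)+o(1).$$
By (\ref{slopes}) we have $\omega\le k'/8\ell$, so the first two terms add up to at most $-k^2\log2/32\ell$. Also $k'\le kB$ and $s\omega\le kB$. Comparison with (\ref{lower}) yields
$$\frac{k^2\log2}{32\ell}\le kB\bigl(4\sigma+\log(24k/\eta)\bigr),$$
and the theorem follows because $32/\log2<50$. \qed

\section{Values of admissible functions at rational points}\label{secvalues}

In this section we build from an admissible function $f$ a system to which Theorem \ref{count} applies. Fix positive integers $m$ and $r$. The letter $C$ and the implied constants now denote positive numbers depending only on $f$, $m$ and $r$.

\subsection{Dilating by primes}\label{dilate}
With $z=e^{2\pi ix}$, the function $\Lambda=e^{2\pi iy(x)}$ is algebraic over $\QQ(z)$. Hence so is
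$$g=y'(x)=\frac z\Lambda\,\frac{d\Lambda}{dz},$$
and $g$ is not constant. Fix $0<\eta_0\le\frac12$ so that $f$ is holomorphic on the complex $\eta_0$--neighborhood of $I$ and the real points of this neighborhood lie in $(0,1)$.

Let $J$ be large, and let $j_1,\dots,j_m$ be distinct primes in $(J/2,J]$. Suppose $x_0\in\RR$ and $b_1,\dots,b_m\in\ZZ$ satisfy $j_\al x_0-b_\al\in I$ for all $\al$. Let $U$ be the closed disc of radius $\eta=\eta_0/J$ about $z_0=e^{2\pi ix_0}$. On $U$ write $z=e^{2\pi ix}$ with $|x-x_0|<\eta$, and put $x_\al=j_\al x-b_\al$. Then $x_\al$ stays within $\eta_0$ of $I$, and $x_\al\in I$ whenever $j_\al x\in I+\ZZ$. Define holomorphic functions near $U$ by
$$w_\al=-4\pi^2\kappa^{-1}f(x_\al),\qquad v_\al=2\pi i\,j_\al\,y(x_\al),\qquad g_\al=y'(x_\al).$$
Thus $g_\al$ is a branch of $g(z^{j_\al})$, and
\begin{equation}\label{wvg}
z\frac{dw_\al}{dz}=v_\al,\qquad z\frac{dv_\al}{dz}=j_\al^2g_\al.
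\end{equation}

The next lemma is the only place where we use that $y$ is not affine.

\begin{lemma}\label{logs}
If $J\ge C$, then $v_1,\dots,v_m$ are algebraically independent over $\CC(z)$.
\end{lemma}

\begin{proof}
Put $\Lambda_\al=e^{2\pi iy(x_\al)}$. The derivatives of the $v_\al$ lie in the algebraic function field $\CC(z,\Lambda_1,\dots,\Lambda_m)$. If the $v_\al$ are algebraically dependent, then by Ostrowski's theorem on primitives \cite{Ost} some combination $u=\sum c_\al v_\al$, with complex coefficients not all zero, lies in this field. On the associated compact Riemann surface, $du=\sum c_\al j_\al\,d\Lambda_\al/\Lambda_\al$ has at most simple poles. So $u$ has no poles and is constant. Therefore
\begin{equation}\label{grel}
\sum_\al c_\al j_\al^2g_\al=0.
\end{equation}

Let $\Sigma$ be the finite set of points over which some branch of $g$ has a pole. It is nonempty because $g$ is not constant. It lies in $\CC^*$, since $g=(d\Lambda/\Lambda)/(dz/z)$ is finite over $0$ and $\infty$. The prime $j_\al$ exceeds the degree of $g$ over $\CC(z)$, so the minimal polynomial of $g$ stays irreducible when $z^{j_\al}$ is substituted for $z$. Consequently the points over which some branch of $g_\al$ has a pole form exactly the set
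$$\Sigma_\al=\{\beta\mid\beta^{j_\al}\in\Sigma\}.$$
This set has $j_\al|\Sigma|$ elements. Two different sets $\Sigma_\al$ share at most $|\Sigma|^2$ points, because $\beta$ is determined by two powers with coprime exponents. If $J\ge2m|\Sigma|$, each $\Sigma_\al$ thus contains a point lying in none of the others. Over that point only one term of (\ref{grel}) can have a pole, and so $c_\al=0$. This holds for every $\al$, which is a contradiction.
\end{proof}

\subsection{A differential system for the dilates}
Choose a nonzero $p\in\ZZ[z]$ so that the minimal polynomial $\Psi(z,\gamma)$ of $pg$ over $\QQ(z)$ lies in $\ZZ[z,\gamma]$. It is monic in $\gamma$, of degree $d_0$ say. Let $\delta\in\ZZ[z]$ be the resultant of $\Psi$ and $\Psi_\gamma$. It is nonzero, and $\delta\equiv\Psi^*\Psi_\gamma$ modulo $\Psi$ for some $\Psi^*\in\ZZ[z,\gamma]$. Set
$$S=\ZZ[z,\gamma_1,\dots,\gamma_m]\big/\bigl(\Psi(z^{j_1},\gamma_1),\dots,\Psi(z^{j_m},\gamma_m)\bigr),\qquad q=z\prod_\al p(z^{j_\al})\,\delta(z^{j_\al})^2.$$
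The algebra $S_\QQ=S\otimes_{\ZZ[z]}\QQ(z)$ is a finite product of fields, and $d/dz$ extends uniquely to a derivation $\partial$ of it. Extend $\partial$ to $S_\QQ[Y_0,\dots,Y_m]$ by
\begin{equation}\label{deriv}
\partial Y_0=\frac1z,\qquad\partial Y_\al=-\frac{j_\al^2\,\gamma_\al}{z\,p(z^{j_\al})}\,Y_0\quad(1\le\al\le m).
\end{equation}
This does not raise the total degree in the variables $Y$. Given $L\ge1$, let $\mathbf e$ be the column of all monomials in the $\gamma_\al$ and $Y_0,\dots,Y_m$ which have degree less than $d_0$ in each $\gamma_\al$ and total degree at most $L$ in the $Y$'s. Define $\Omega$ by $q\,\partial\mathbf e=\Omega\mathbf e$. If a row vector $P$ is identified with the element $P\mathbf e$, then $\nabla$ becomes $q\partial$.

\begin{lemma}\label{size}
The matrix $\Omega$ has entries in $\ZZ[z]$, and the system $qF'=\Omega F$ has size at most $C(L+\log J)$.
\end{lemma}

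\begin{proof}
The Taylor map $\cT(P)=\sum_t(q\tau)^t\partial^tP/t!$ is a ring homomorphism into power series in $\tau$, and $\cT\mathbf e=\sum_t\Omega_t\mathbf e\,\tau^t$.

We first show that $\cT(S)\subset S[[\tau]]$, by Eisenstein's argument. Fix $\al$, drop it from the notation, and evaluate $\delta$, $\Psi_\gamma$ and $\Psi^*$ at $(z^j,\gamma)$. Since $\cT z=z+q\tau$, we have $\cT(z^j)=z^j+\delta^2\chi$ with $\chi\in\tau\ZZ[z,\tau]$. For an unknown $\psi$,
$$\Psi(z^j+\delta^2\chi,\ \gamma+\delta\psi)=\delta\Psi_\gamma\psi+\delta^2\Theta(\chi,\psi),$$
where $\Theta$ is a polynomial over $S$ in the ideal $(\chi,\psi^2)$. The right side vanishes if $\psi=-\Psi^*\Theta(\chi,\psi)$, and iteration solves this equation in $\tau S[[\tau]]$. As $\Psi_\gamma$ is a unit of $S_\QQ$, the polynomial $\Psi(\cT(z^j),\cdot)$ has only one root with constant term $\gamma$. Hence $\cT\gamma=\gamma+\delta\psi\in S[[\tau]]$.

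Next, if $u\in\ZZ[z]$ divides $q$, then $\cT u\in u(1+\tau\ZZ[z,\tau])$, so $q\cT(1/u)\in\ZZ[z][[\tau]]$. Since $\frac d{d\tau}\cT P=q\cT(\partial P)$, Equation (\ref{deriv}) shows that
$$\tfrac d{d\tau}\cT Y_0\in\ZZ[z][[\tau]],\qquad\tfrac d{d\tau}\cT Y_\al\in(\cT Y_0)\,S[[\tau]].$$
Up to order $T$, each integration contributes a denominator dividing $\operatorname{lcm}(1,\dots,T)\le3^T$. We may therefore take $\fd_T=\operatorname{lcm}(1,\dots,T)^{2L}\le9^{LT}$. The case $T=1$ shows that $\Omega$ is integral.

Finally, substituting $z^j$ for $z$ does not change norms. From (\ref{deriv}) and the formula $\partial\gamma=-jz^{j-1}\Psi_z\Psi^*/\delta$ we get $\|q\|\le C$ and $\|\Omega\|\le CLJ^2$, and both $q$ and $\Omega$ have degree at most $CJ$. By (\ref{recursion}), $\Omega_t$ has degree at most $CJt$, and $\|\Omega_{t+1}\|\le CLJ^2\|\Omega_t\|$.
\end{proof}

We now write down solutions. For $\xi\in U$, let $\log(z/\xi)$ be the branch on $U$ which vanishes at $\xi$. Define a homomorphism $\ev_\xi$ of $\QQ(z)$--algebras from $S_\QQ[Y_0,\dots,Y_m]$ to the meromorphic functions near $U$ by
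\begin{equation}\label{evaluation}
\gamma_\al\mapsto p(z^{j_\al})g_\al,\qquad Y_0\mapsto\log(z/\xi),\qquad Y_\al\mapsto w_\al-v_\al\log(z/\xi).
\end{equation}
By (\ref{wvg}) and (\ref{deriv}), it carries $\partial$ to $d/dz$. Thus $F_\xi=\ev_\xi(\mathbf e)$ is a holomorphic solution of the system. The purpose of the term $v_\al\log(z/\xi)$ is that the numbers $v_\al(\xi)$ never appear in the Taylor series of $F_\xi$ at $\xi$. The price is that $F_\xi$ depends on $\xi$, but the dependence is mild.

\begin{lemma}\label{solutions}
Suppose $J\ge C$.
\begin{enumerate}
\item[\rm(i)] The solutions $F_\xi$ span a complex vector space of dimension at most $L+1$.
\item[\rm(ii)] There is a submodule $\cE_0$ of dimension at least $L^{m+1}/(m+1)!$ such that each nonzero $P\in\cE_0$ has $PF_\xi\equiv0$ for at most $L$ points $\xi\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $F_\xi$ is a polynomial of degree at most $L$ in $\log(\xi/z_0)$, with coefficients independent of $\xi$. This proves (i).

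The restriction of $\ev_\xi$ to $S_\QQ$ does not depend on $\xi$, and it is injective on one field factor $\cK$ of $S_\QQ$. The derivation preserves $\cK$, since it kills idempotents. Let $\cE_0$ be the space of polynomials in $Y_0,\dots,Y_m$ over $\cK$ of degree at most $L$. This is a submodule of dimension at least $\binom{L+m+1}{m+1}$.

Given a nonzero $P\in\cE_0$, regard its coefficients as algebraic functions near $U$, and consider the polynomial
$$P(Y,\ w_1-v_1Y,\ \dots,\ w_m-v_mY)$$
in one variable $Y$. Its coefficient of $Y^{\deg P}$ is the top homogeneous part of $P$ evaluated at $(1,-v_1,\dots,-v_m)$. This is nonzero by Lemma \ref{logs}. So the polynomial has at most $L$ roots in the field of meromorphic functions. The functions $\log(z/\xi)$ are distinct, and (ii) follows.
\end{proof}

\subsection{Simultaneous special values}
For $\mathbf t=(t_1,\dots,t_r)\in\CC^r$, let $V_d(n,\mathbf t)\subset\CC$ be the set of values at $\mathbf t$ of the polynomials over $\QQ(\zeta_n)$ of degree at most $d$. Call a complex number \emph{$(n,d,\mathbf t)$--special} if it is a root of a nonzero polynomial of degree at most $d$ with coefficients in $V_d(n,\mathbf t)$.

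\begin{proposition}\label{simult}
In the situation of Subsection \ref{dilate}, suppose $J\ge C$, and let $N,d,L$ be positive integers with $L^{m-r-1}\ge CNd^{m+r}$. Consider the roots of unity $\xi$ with $|\xi-z_0|\le\eta/4$ for which there exist $n\le N$ and $\mathbf t\in\CC^r$ such that $\xi^n=1$ and all $m$ numbers $f(x_\al(\xi))$ are $(n,d,\mathbf t)$--special. There are at most
$$C\bigl(J+Nd^{m+r}L^{r+3}\log(NJ)\bigr)$$
such points $\xi$.
\end{proposition}

\begin{proof}
Discard the zeros of $q$, of which there are at most $CJ$. We may assume that $k\ge2L$ points remain. We verify hypothesis (ii) of Theorem \ref{count} at one such point $\xi$.

Write $\theta_\al=f(x_\al(\xi))$ and $V_d=V_d(n,\mathbf t)$. Let $c_\al\ne0$ be the leading coefficient of the equation for $\theta_\al$. Repeated use of that equation shows that
$$c_\al^L\theta_\al^\nu\in\sum_{0\le i<d}V_{dL}\,\theta_\al^i\qquad(0\le\nu\le L).$$
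By (\ref{evaluation}), each nonzero entry of $F_\xi(\xi)$ is a product of three factors. These are one of the $d_0^m$ monomials in the numbers $p(\xi^{j_\al})g_\al(\xi)$, one of $L+1$ powers of $-4\pi^2/\kappa$, and a monomial of degree at most $L$ in the $\theta_\al$. After multiplication by $\prod_\al c_\al^L$, all entries therefore lie in a sum of $d_0^m(L+1)d^m$ scalar multiples of $V_{mdL}$. The latter is a vector space over $\QQ(\zeta_n)\supset\QQ(\xi)$, of dimension at most $N(mdL+1)^r$ over $\QQ$. So (ii) holds with
$$B\le CNd^{m+r}L^{r+1}.$$

Lemma \ref{solutions} gives (i) with $\ell=L+1$. It also gives (iii), since $k\ge2L$ and the assumption on $L$ ensures that $L^{m+1}/(m+1)!\ge16\ell B$. Now apply Theorem \ref{count}, using Lemma \ref{size}, the value $\eta=\eta_0/J$, and the trivial bound $k\le N^2$ inside the logarithm.
\end{proof}

\subsection{Almost all values}
It remains to pass from $m$ simultaneous values to one. The point is that a large subset of $\ZZ/n$ contains many configurations $j_1u,\dots,j_mu$.

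\begin{theorem}\label{arith}
Let $f$ be admissible on $I$, let $r\ge1$ and let $0<\ep<1$. There exist $c>0$ and an $\ep$--sparse set $\cN$ with the following property. For every $n\notin\cN$ and every $\mathbf t\in\CC^r$, there are at most $n^{1-c}$ integers $a\in nI$ for which $f(a/n)$ is $(n,n^c,\mathbf t)$--special.
\end{theorem}

\begin{proof}
Choose $m$ with $(m-r-1)\ep\ge4(r+3)$, and put
$$c=\frac{\ep}{4(4m+r+2)}.$$
Constants may now depend on $\ep$ as well. Let $\cN$ be the set of $n$ for which the conclusion fails. Take $N$ large, suppose that $\cN_N=\cN\cap(N/2,N]$ is nonempty, and set
$$d=\lfloor N^c\rfloor,\qquad J=N^{2c},\qquad L=\lfloor N^{\ep/(2r+6)}\rfloor.$$
For each $n\in\cN_N$ there are a vector $\mathbf t_n$ and a set $G_n$ of more than $nN^{-c}$ integers $a\in nI$ such that $f(a/n)$ is $(n,d,\mathbf t_n)$--special. Regard $G_n$ as a subset of $\ZZ/n$.

Let $Q\gg J/\log J$ be the number of primes in $(J/2,J]$. At most $1/c$ of them divide $n$, and each of the others permutes $\ZZ/n$. For $u\in\ZZ/n$, let $\nu(u)$ count the primes $j\in(J/2,J]$ with $ju\in G_n$. The mean of $\nu$ is at least $\frac12QN^{-c}$, which tends to infinity. Since $\binom\nu m\ge\max(\nu-m,0)^m/m!$, convexity gives
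$$\sum_{u\in\ZZ/n}\binom{\nu(u)}m\gg N^{1-mc}Q^m.$$
Sum this over $n\in\cN_N$. There are at most $Q^m$ sets of $m$ primes. For one such set $\{j_1,\dots,j_m\}$ there are consequently $\gg|\cN_N|N^{1-mc}$ pairs $(n,u)$ with
$$j_1u,\dots,j_mu\in G_n.$$

Different pairs may give the same root of unity $\zeta_n^u$. By the divisor bound, for each $n$ only $N^{1-2mc+o(1)}$ residues have $\gcd(u,n)>N^{2mc}$, and we may discard them. Since $\zeta_n^u$ has order $n/\gcd(u,n)$, a given root of unity comes from at most $N^{2mc}$ of the remaining pairs. This leaves $\gg|\cN_N|N^{1-3mc}$ distinct roots of unity. Cover the circle by $O(J)$ arcs of length $\eta_0/4J$. One of them contains
$$\gg|\cN_N|N^{1-(3m+2)c}$$
of our points. Take one of these points as $z_0$.

We are now in the situation of Subsection \ref{dilate}. At each point $\xi=\zeta_n^u$ of the chosen arc, $x_\al(\xi)=a/n$ with $a\in G_n$, so Proposition \ref{simult} counts all these points. It applies because $L^{m-r-1}\gg N^2$, whereas $Nd^{m+r}\le N^{5/4}$. Hence
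$$|\cN_N|N^{1-(3m+2)c}\ll N^{1+(m+r)c+\ep/2}\log N,$$
that is, $|\cN_N|\ll N^{3\ep/4}\log N$. Summing over dyadic ranges shows that $\cN$ is $\ep$--sparse.
\end{proof}

The uniformity in $\mathbf t$ allows us to take other values of $f$ as the parameters.

\begin{corollary}\label{tuples}
With $c$ and $\cN$ as in Theorem \ref{arith}, let $n\notin\cN$. For all but at most $rn^{r-c}$ of the $r$--tuples of integers $a_1,\dots,a_r\in nI$, the numbers $f(a_1/n),\dots,f(a_r/n)$ are $(n,n^c)$--independent.
\end{corollary}

\begin{proof}
Put $\theta_i=f(a_i/n)$ and suppose the tuple is not independent. Let $i$ be least such that $(\pi,\theta_1,\dots,\theta_i)$ is a zero of a nonzero polynomial over $\QQ(\zeta_n)$ of degree at most $n^c$. Since $\pi$ is transcendental, $i\ge1$. By minimality the polynomial remains nonzero when $\pi,\theta_1,\dots,\theta_{i-1}$ are substituted into it. So $\theta_i$ is $(n,n^c,\mathbf t)$--special for $\mathbf t=(\pi,\theta_1,\dots,\theta_{i-1},0,\dots,0)$. Once $a_1,\dots,a_{i-1}$ are given, this leaves at most $n^{1-c}$ choices for $a_i$. There are $r$ choices for $i$ and at most $n$ for each other coordinate.
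\end{proof}

\section{Applications to knots and volumes}

\subsection{The Chern--Simons and rho invariants}
We can now prove the result described in the introduction.

\begin{theorem}\label{main}
Suppose $K$ is a knot in a homology sphere with a curved arc parameterized by $I$. For every $r\ge1$ and $0<\ep<1$ there exist $c>0$ and an $\ep$--sparse set $\cN$ such that the following holds for $n\notin\cN$. For all but at most $rn^{r-c}$ of the $r$--tuples of integers $a_1,\dots,a_r\in nI$, the Chern--Simons invariants
$$cs(A_{n,a_1}),\ \dots,\ cs(A_{n,a_r})$$
are $(n,n^c)$--independent, and so are the rho invariants $\varrho_{X_n}(A_{n,a_1}),\dots,\varrho_{X_n}(A_{n,a_r})$.
\end{theorem}

\begin{proof}
By Proposition \ref{csformula} and Equation (\ref{rhocs}), the two invariants of $A_{n,a}$ are congruent modulo $\ZZ$ to $nf(a/n)$ and $-4nf(a/n)$, where $f$ is admissible. Apply Corollary \ref{tuples} and the observation following Definition \ref{defind}.
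\end{proof}

The total number of tuples is asymptotic to $(|I|n)^r$, so the proportion of exceptions is $O(n^{-c})$. For $r=1$ the theorem says that all but $n^{1-c}$ of the connections $A_{n,a}$ have invariants which are not algebraic of degree at most $n^c$ over $\QQ(\zeta_n)$. In particular these invariants are irrational.

\subsection{Example: Two-bridge knots}
We find curved arcs by deforming binary dihedral representations.

\begin{proposition}\label{twobridge}
Every hyperbolic two-bridge knot has a curved arc. In fact it has a nonabelian binary dihedral character all of whose Galois conjugates lie on curved arcs.
\end{proposition}

\begin{proof}
The knot group is generated by two meridians $\mu,\mu'$. Put $s=\tr\mu$ and $u=\tr(\mu'\mu^{-1})$, and let $p$ be the determinant of the knot. By Riley \cite{Ril}, the characters of nonabelian $SL(2,\CC)$ representations form a plane curve $\Phi(s,u)=0$, where $\Phi\in\ZZ[s,u]$ is monic of degree $(p-1)/2$ in $u$. By Klassen \cite{Kla}, there are $(p-1)/2$ nonabelian binary dihedral characters. They have $s=0$ and $-2<u<2$. So they account for all roots of $\Phi(0,u)$, and these roots are simple and real.

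Near each binary dihedral character the curve is therefore the graph of an analytic function $u(s)$ which is real for real $s$. For $x$ near $\frac14$ set
$$\rho_x(\mu)=e^{2\pi ix},\qquad\rho_x(\mu')=\cos2\pi x+(i\cos\psi+j\sin\psi)\sin2\pi x.$$
Since $|u(0)|<2$, there is an analytic choice of $\psi\in(0,\pi)$ for which $\rho_x(\mu'\mu^{-1})$ has trace $u(2\cos2\pi x)$. An irreducible pair of matrices is determined up to conjugacy by its character, so $\rho_x$ is a representation of the knot group. This is an arc.

If it is not curved, then $y$ has constant slope. The slope is rational, since $e^{2\pi ix}$ and $e^{2\pi iy}$ are algebraically dependent. Some nontrivial peripheral element then has constant trace along the arc, and hence along the component of $\Phi=0$ containing it. But there is a component, containing a discrete faithful character, on which no nontrivial peripheral element has constant trace \cite[Proposition 1.1.1]{CGLS}. Its Galois conjugates have the same property. Since $\Phi$ is monic in $u$, this component meets the line $s=0$, and any point of intersection is a character of the required kind.
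\end{proof}

\subsection{Example: Homology spheres}
If $K$ has Alexander polynomial $1$, then every $X_n$ is an integral homology sphere. We exhibit such a knot with a curved arc.

\begin{theorem}\label{spheres}
An untwisted Whitehead double $K$ of the right hand trefoil has a curved arc. Its cyclic branched covers are thus integral homology spheres to which Theorem \ref{main} applies. In particular, the Chern--Simons invariants of flat $SU(2)$ connections on homology spheres are not all rational, and no number field contains them all.
\end{theorem}

\begin{proof}
Let $W$ be the exterior of the Whitehead link, with meridians $\mu,\mu_1$ and longitudes $\lambda,\lambda_1$. Both longitudes are null-homologous in $W$. The exterior of $K$ is obtained by gluing on the trefoil exterior, with $\lambda_1$ identified with its meridian and $\mu_1$ with its longitude. If instead we attach a solid torus killing $\mu_1\lambda_1^6$, we get the exterior of a twist knot $K'$ with six full twists. This is a hyperbolic two-bridge knot. The curves $\mu,\lambda$ are the meridian and longitude of both $K$ and $K'$.

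Let $\rho$ be a binary dihedral representation of the group of $K'$ supplied by Proposition \ref{twobridge}. As $\lambda_1$ lies in the commutator subgroup, $\rho(\lambda_1)$ has odd order. It is not $1$. For otherwise $\rho(\mu_1)=1$, and $\rho$ would factor through the group of the unknot. An odd order is preserved by squaring, so after replacing $\rho$ by a Galois conjugate we may assume that $\rho(\lambda_1)$ is conjugate to $e^{2\pi it}$ with $\frac16\le t\le\frac13$.

Take a short curved arc through $\rho$ and restrict it to $\pi_1W$. Multiply it by the character $\pi_1W\to\{\pm1\}$ taking $\mu$ to $1$ and $\mu_1$ to $-1$. This does not change the images of $\mu$, $\lambda$ or $\lambda_1$, and the resulting family satisfies
$$\rho_x(\mu_1)=-\rho_x(\lambda_1)^{-6}.$$
Moreover $\rho_x(\lambda_1)$ is conjugate to $e^{2\pi it(x)}$ with $\frac1{12}<t(x)<\frac5{12}$. These are the boundary values of the trefoil representations in Example \ref{trefoil}. Hence the family extends, analytically in $x$, over the trefoil exterior. The result is an arc for $K$ with the same function $y$, so it is curved. The last assertion follows from the case $r=1$ of Theorem \ref{main}, since $n^c$ is unbounded.
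\end{proof}

\subsection{Volumes}
Schl\"afli's formula (see \cite{CHK}) provides further admissible functions. Let $\Lob(\theta)=-\int_0^\theta\log|2\sin u|\,du$ be the Lobachevsky function.

\begin{corollary}\label{volumes}
Theorem \ref{arith} and Corollary \ref{tuples} apply to each of the following functions of $x$, on any compact subinterval of the stated range.
\begin{enumerate}
\item[\rm(i)] $\Lob(\pi x)$, for $0<x<1$.
\item[\rm(ii)] The volume of the regular spherical tetrahedron with dihedral angle $2\pi x$, for $\arccos\frac13<2\pi x<\pi$.
\item[\rm(iii)] The volume of the hyperbolic cone manifold with angle $2\pi x$ along any given hyperbolic knot, for sufficiently small $x>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) take $2\pi iy=\log(2\sin\pi x)$, and note that $(2\sin\pi x)^2=2-z-z^{-1}$.

In (ii) let $2\pi y$ be the edge length. Then $\cos2\pi y=\cos2\pi x/(1-2\cos2\pi x)$, and the derivative of the volume is $12\pi^2y$. The function $y$ is not affine, because $y'$ is unbounded at the left end of the range.

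In (iii) the derivative of the volume is $-\pi l(x)$, where $l(x)$ is the length of the singular curve. This length is real analytic, positive, and tends to $0$ with $x$ \cite{NZ,CHK}. We have $e^l=\Lambda\overline\Lambda$ for an eigenvalue $\Lambda$ of the longitude, and both factors are algebraic over $\QQ(z)$ by \cite{CCGLS}. Take $2\pi iy=l$. If $l$ were affine, it would have nonzero real slope, and $e^l$ would be transcendental over $\CC(e^{2\pi ix})$.
\end{proof}

Milnor \cite{Mil} conjectured that the numbers $\Lob(\pi a/n)$, with $0<a<n/2$ and $a$ prime to $n$, are linearly independent over $\QQ$. Reduced fractions are equidistributed, and $\varphi(n)=n^{1-o(1)}$. So (i) implies that, for any $r$, any $\delta>0$ and all $n$ outside an $\ep$--sparse set, a proportion at least $1-\delta$ of the $r$--element subsets of Milnor's list are linearly independent. Likewise (ii) shows that, for regular tetrahedra, the rationality asked about in \cite{CS} fails for a set of rational angles of density one when these are ordered by denominator.

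\subsection{Concluding remarks and open problems}
The sparse set in Theorem \ref{main} is there because the proof needs more roots of unity than their degree, and a single value of $n$ does not supply enough. We expect the conclusion to hold for all large $n$. It would also be interesting to name one connection whose invariant is irrational.

The values are presumably transcendental. Our argument stops at degree $n^c$, because a relation of very large degree does not lower the number $B$ in Theorem \ref{count}.

Finally, we have not settled the case of $1/k$ surgery on a fixed hyperbolic knot. There the peripheral eigenvalues are determined by the relation $\mu\lambda^k=1$. They are in general not roots of unity, and we know of no substitute for the dilations of Section \ref{secvalues}. For this reason the irrationality conjectured in \cite{NST}, for a particular connection on a surgery on the knot $5_2$, does not follow from our results. Nor do they decide whether the $SU(3)$ Casson invariant of \cite{BH}, whose correction term involves a signed sum over all irreducible flat $SU(2)$ connections, can be irrational.

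\end{document}
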